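\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\DeclareMathOperator*{\esssup}{ess\,sup}
\DeclareMathOperator{\Ent}{Ent}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cT}{\mathcal{T}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title[Equilibrium and phase separation for a jump dynamics]{Approach to Equilibrium and Phase Separation in the Widom-Rowlinson Jump Dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We describe the long-time behavior of the infinite two-component jump dynamics in $\R^d$ introduced by Bara\'nska and Kozitsky. The repulsion is bounded and has finite range, and jumps longer than this range are allowed. The initial state is any ergodic sub-Poissonian state, and no smallness of the densities or of the potential is assumed. We prove that the system approaches the Gibbs states with the one pair of activities that is compatible with the conserved densities. For jumps of finite variance, this holds outside a set of times of finite logarithmic measure. For jumps with stable-like tails, it holds along all times, and also in specific relative entropy. At low density the limit is a single ergodic state. At high density and $d\geq 2$, a homogeneous mixture separates into two phases, whose proportions obey the lever rule.
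\end{abstract}
\maketitle

\section{Introduction}

\subsection{Posing}
Bara\'nska and Kozitsky \cite{BK} introduced a conservative dynamics for the Widom-Rowlinson gas \cite{WR}. Infinitely many particles of two types hop in $\R^d$, and a jump is hindered by the particles of the opposite type located near its target. They constructed the evolution $\mu_0\mapsto\mu_t$ of sub-Poissonian states for all $t>0$. They also derived a kinetic equation on a bounded time interval and found that its constant solutions lose stability at high density. The corresponding Markov process was constructed later by Kozitsky and R\"ockner \cite{KR}.

The model is of interest because its equilibrium version has a phase transition \cite{Ru,CCK,GH}. The basic questions are therefore whether the infinite system relaxes to equilibrium, which equilibrium it selects, and whether a dense homogeneous mixture really separates. The results of \cite{BK,KR} do not reach the limit $t\to\infty$.

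The usual tool for such questions is Holley's free energy method \cite{H}. For birth-and-death dynamics in the continuum it was recently implemented by Jahnel, K\"oppl, Steenbeck and Zass \cite{JKSZ}. There the activity is a parameter of the generator. In a conservative dynamics it is not, and the method only leads to \emph{canonical} Gibbs states, that is, to mixtures over all activities. See Georgii \cite{G} for lattice jump processes, and \cite{FRZ} for stationary states of interacting Brownian particles. This leaves the limit undetermined even at low density. Indeed, ergodicity can be lost as $t\to\infty$, so the system might split into growing regions with different activities and the correct mean density. This can be ruled out for systems with attractiveness or duality \cite{Li}, and it does not arise for local perturbations of equilibrium \cite{LY}. Neither situation is ours. To our knowledge, the equilibrium selected by an infinite conservative system in the continuum has not been identified before in the presence of a phase transition.

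\subsection{Presenting the results}
Theorems \ref{T1} and \ref{T2} state that, at all densities, the limiting activities are nonrandom and are fixed by the initial densities. Theorems \ref{T3} and \ref{T4} describe the limit: one phase at low density, two separated phases at high density.

For jumps of finite variance, the proof consists of three steps.
\begin{itemize}
\item[(a)] The dissipation $D(\mu_t)$ of the free energy is integrable in time. Hence $tD(\mu_t)\to0$ outside a thin set of times.
\item[(b)] By time $t$, the empirical densities have changed only on scales of order $\int_0^t\sqrt{D(\mu_\tau)}\,d\tau=o(\sqrt t)$. On the scale $\sqrt t$ they keep their initial values.
\item[(c)] If $\ell^2D$ is small, the local activities are constant throughout a cube of side $\ell$.
\end{itemize}
The ranges of scales in (b) and (c) just meet at $\ell=\sqrt t$. Step (b) is a particle analog of the dissipation inequality of Kohn and Otto \cite{KO}. Step (c) is a two-block estimate in the spirit of \cite{GPV}, and it contains the main difficulty. A cluster of $n$ particles can lower the jump rates by a factor $e^{-cn}$, whereas the free energy controls only the mean of $n\log n$. We show that small dissipation by itself excludes such obstacles along a typical segment of length $\ell$, see Lemma \ref{move}.

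Section \ref{S2} introduces the model and its Gibbs states. Section \ref{S3} contains the results and comments, including what is left open. Steps (a) and (b) are made in Section \ref{S4}, and step (c) in Section \ref{S5}. In Section \ref{S6} we remove the exceptional times for stable-like jumps. Section \ref{S7} identifies the limit at low and at high density.

\section{Preliminaries and the Model}\label{S2}

\subsection{Configurations and states}
Let $\Gamma^2$ be the space of pairs $\gamma=(\gamma_0,\gamma_1)$ of locally finite subsets of $\R^d$. We write $\gamma+x^i$ and $\gamma-x^i$ for adding and removing a particle of type $i$ at $x$. The restriction of $\gamma$ to $\Lambda\subset\R^d$ is $\gamma_\Lambda$, and $\theta_v$ shifts all particles by $-v$. Set
\begin{gather*}
N_i(\Lambda)=|\gamma_i\cap\Lambda|,\qquad N(\Lambda)=N_0(\Lambda)+N_1(\Lambda),\\
\Lambda_\ell=[0,\ell)^d,\qquad X_i^\ell=\ell^{-d}N_i(\Lambda_\ell),\qquad X^\ell=(X_0^\ell,X_1^\ell).
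\end{gather*}
A function $G$ is \emph{local} if it depends only on $\gamma_\Lambda$ for a bounded $\Lambda$. It is \emph{tame} if also $|G|\le C(1+N(\Lambda))$. A \emph{state} is a probability measure $\mu$ on $\Gamma^2$. We write $\mu(G)=\int G\,d\mu$ and $\mu(G;A)=\mu(G\one_A)$, and $\mu^\Lambda$ is the law of $\gamma_\Lambda$. Convergence of states means convergence on all bounded measurable local functions.

The Lebesgue-Poisson measure $\lambda$ is Lebesgue measure divided by $n_0!\,n_1!$ on the configurations with $n_0$ and $n_1$ particles. The Poisson state $\pi$ with unit densities has $\pi^\Lambda=e^{-2|\Lambda|}\lambda$. A state is \emph{sub-Poissonian} if its correlation function satisfies $k(\eta)\le C^{|\eta|}$, where $|\eta|=|\eta_0|+|\eta_1|$. In this case $R^\Lambda=d\mu^\Lambda/d\lambda$ exists and, for $\eta$ in $\Lambda$,
\begin{equation}\label{kR}
\begin{aligned}
k(\eta)&=\int_{\xi\subset\Lambda}R^\Lambda(\eta\cup\xi)\,\lambda(d\xi),\\
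R^\Lambda(\eta)&=\int_{\xi\subset\Lambda}(-1)^{|\xi|}k(\eta\cup\xi)\,\lambda(d\xi).
\end{aligned}
\end{equation}
In particular, $R^\Lambda\le k$. The reduced Palm measures $P^i_x$ of $\mu$ are defined by
\begin{equation}\label{palm}
\mu\Big(\sum_{x\in\gamma_i}G(x,\gamma-x^i)\Big)=\int_{\R^d}P_x^i\big(G(x,\cdot)\big)\,dx .
\end{equation}
For sub-Poissonian $\mu$, the correlation function of $P_x^i$ is $k(\cdot+x^i)$. If $\mu$ is translation invariant with finite densities $\rho_i=\mu(X_i^1)$, we take the version in which $P_x^i$ is the translate of $P_0^i$. Its total mass is $\rho_i$.

For finite measures $\alpha$ and $\beta$, put $\Ent(\alpha|\beta)=\beta(f\log f-f+1)$ if $\alpha=f\beta$, and $\Ent(\alpha|\beta)=\infty$ if there is no such $f$. This quantity is lower semicontinuous in total variation, and it is the supremum of its values for the projections to bounded sets. It dominates the squared Hellinger distance:
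\begin{equation}\label{hell}
\int\big(\sqrt{d\alpha}-\sqrt{d\beta}\big)^2\le\Ent(\alpha|\beta).
\end{equation}
For probability measures one has the entropy inequality $\alpha(G)\le\Ent(\alpha|\beta)+\log\beta(e^G)$.

\subsection{The model}
Let $\phi:\R^d\to[0,\bar\phi]$, $0<\bar\phi<\infty$, be measurable and even, with $\phi(x)=0$ for $|x|>r_\phi$. Put $\langle\phi\rangle=\int\phi\,dx$ and
\[
E_i(y,\gamma)=\sum_{x\in\gamma_{1-i}}\phi(y-x),\qquad H(\eta)=\sum_{x\in\eta_0}E_0(x,\eta).
\]
The generator is that of \cite{BK} with $\phi_0=\phi_1=\phi$:
\[
(LG)(\gamma)=\sum_{i=0,1}\sum_{x\in\gamma_i}\int a_i(x-y)e^{-E_i(y,\gamma)}\big[G(\gamma-x^i+y^i)-G(\gamma)\big]dy .
\]
The kernels $a_i\geq0$ are even and integrable, and $\alpha=\max_i\int a_i\,dx$. We always assume one of the following two conditions.
\begin{itemize}
\item[(D)] \emph{Diffusive jumps.} For $i=0,1$, $\int|x|^2a_i(x)dx<\infty$, and $a_i\geq a_*>0$ on a ball about the origin of radius larger than $r_\phi$. In this case we set $s=2$.
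\item[(S)] \emph{Stable-like jumps.} For some $s\in(0,2)$, both functions $a_i(x)(1+|x|)^{d+s}$ are bounded above and below by positive constants.
\end{itemize}
For example, Gaussian kernels satisfy (D) for every $\phi$. In both cases,
\begin{equation}\label{sig}
\int a_i(v)\min\{1,|v|/\ell\}^2dv\le C\ell^{-s},\qquad \ell\geq1 .
\end{equation}
Unless stated otherwise, $C$ and $c$ are positive constants that may depend on the model and on the initial state, but not on times or length scales.

The correlation functions evolve by $dk_t/dt=L^\Delta k_t$, where
\begin{equation}\label{LD}
\begin{aligned}
(L^\Delta k)(\eta)={}&\sum_{i}\sum_{y\in\eta_i}\int a_i(x-y)(Q_y^ik)(\eta-y^i+x^i)\,dx\\
&-\sum_i\sum_{x\in\eta_i}\int a_i(x-y)(Q_y^ik)(\eta)\,dy,\\
(Q_y^ik)(\eta)={}&e^{-E_i(y,\eta)}\int k(\eta\cup\xi)\prod_{w\in\xi}\big(e^{-\phi(y-w)}-1\big)\lambda(d\xi),
\end{aligned}
\end{equation}
and $\xi$ runs over finite configurations of type $1-i$. We use \cite[Theorem 3.5]{BK}: if the correlation function of $\mu_0$ satisfies $k_0(\eta)\le C_0^{|\eta|}$, then this equation has a unique global solution among the functions of at most exponential growth in $|\eta|$. This solution is the correlation function of a unique state $\mu_t$, and
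\begin{equation}\label{ru}
0\le k_t(\eta)\le(C_0e^{\alpha t})^{|\eta|}.
\end{equation}
By uniqueness, translation invariance is preserved.

\begin{definition}
A state $\mu_0$ is \emph{homogeneous} with densities $\rho=(\rho_0,\rho_1)\in(0,\infty)^2$ if it is sub-Poissonian and translation invariant, and $\mu_0(|X^\ell-\rho|)\to0$ as $\ell\to\infty$.
\end{definition}
Every ergodic sub-Poissonian state with positive densities is homogeneous. In particular, this applies to the Poisson state with densities $\rho$.

\subsection{Gibbs states}
A state $\sigma$ is \emph{Gibbs} with activities $z=(z_0,z_1)\in[0,\infty)^2$ if its Palm measures are
\begin{equation}\label{gnz}
P_x^i=z_ie^{-E_i(x,\cdot)}\sigma,\qquad i=0,1 .
\end{equation}
Such a state is sub-Poissonian. For bounded $\Lambda$ and $\omega\in\Gamma^2$, define a probability measure on the configurations in $\Lambda$ by
\[
\nu_\Lambda^\omega(d\eta)=\frac{e^{-H(\eta)}}{Z_\Lambda^\omega}\prod_{i}\prod_{x\in\eta_i}z_ie^{-E_i(x,\omega_{\Lambda^c})}\,\lambda(d\eta).
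\]
We omit $\omega$ when it is empty. By \cite{NZ}, (\ref{gnz}) holds if and only if the $\nu_\Lambda^\gamma$ are the conditional laws of $\gamma_\Lambda$ given $\gamma_{\Lambda^c}$. Translation invariant Gibbs states exist for every $z$, as limit points of spatial averages of the $\nu_\Lambda$.

Let $\Lambda=\Lambda_\ell$, and let $\Lambda^-$ consist of the points at distance more than $r_\phi$ from $\Lambda^c$. Since $\phi\geq0$, we have $Z_{\Lambda^-}\le Z_\Lambda^\omega\le Z_\Lambda\le Z_{\Lambda^-}e^{(z_0+z_1)|\Lambda\setminus\Lambda^-|}$. Thus
\begin{equation}\label{bc}
1\le Z_\Lambda/Z_\Lambda^\omega\le e^{C(z_0+z_1)\ell^{d-1}},\qquad \nu_\Lambda^\omega\le e^{C(z_0+z_1)\ell^{d-1}}\nu_\Lambda .
\end{equation}
Write $z_i=e^{u_i}$. The pressure $p(u)=\lim_\ell\ell^{-d}\log Z_{\Lambda_\ell}$ exists, since $\log Z_\Lambda$ is subadditive and lies between $0$ and $(z_0+z_1)|\Lambda|$.

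\begin{lemma}\label{conv}
The function $p$ is strictly convex on $\R^2$. The pair of densities of a translation invariant Gibbs state with activities $e^{u_i}$ is a subgradient of $p$ at $u$.
\end{lemma}
\begin{proof}
Write $\mathbf n=(N_0(\Lambda),N_1(\Lambda))$. The Hessian of $\log Z_\Lambda$ in $u$ is the covariance matrix of $\mathbf n$ under $\nu_\Lambda$. Given $\gamma_{1-i}$, the process $\gamma_i$ is Poisson with intensity $z_ie^{-E_i}\le z_i$. Conditioning and Jensen's inequality give
\[
\mathrm{Var}(v\cdot\mathbf n)\geq v_i^2\,\nu_\Lambda(N_i(\Lambda))\geq v_i^2z_ie^{-z_{1-i}\langle\phi\rangle}|\Lambda|,\qquad i=0,1 .
\]
This proves the first claim. Next, $\log Z^\omega_\Lambda(u+v)-\log Z^\omega_\Lambda(u)\geq\nu_\Lambda^\omega(v\cdot\mathbf n)$. Integrating over $\omega$ and using (\ref{bc}) gives the second.
\end{proof}

For $\rho\in(0,\infty)^2$, let $\cG_\rho$ be the set of translation invariant Gibbs states with densities $\rho$. By Lemma \ref{conv}, all its elements have the same activities, which we denote by $z(\rho)$. Theorem \ref{T1} shows, in particular, that $\cG_\rho$ is not empty.

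\section{The results}\label{S3}

In this section, $\mu_0$ is homogeneous with densities $\rho$. A \emph{limit point} is the limit of $\mu_{t_j}$ for a sequence $t_j\to\infty$.

\subsection{The approach to equilibrium}

\begin{theorem}\label{T1}
Assume {\rm(D)} or {\rm(S)}, and let $d\geq1$ and $\rho\in(0,\infty)^2$ be arbitrary.
\begin{itemize}
\item[(a)] The family $\{\mu_t\}_{t\geq0}$ is relatively sequentially compact. Each limit point has densities $\rho$ and is a mixture of translation invariant Gibbs states.
\item[(b)] There is a set $\cT\subset[1,\infty)$ with $\int_\cT dt/t<\infty$ such that each limit point along times outside $\cT$ belongs to $\cG_\rho$.
\end{itemize}
In particular, if $\cG_\rho=\{\sigma\}$, then $\mu_t\to\sigma$ as $t\to\infty$ outside $\cT$, and $T^{-1}\int_0^T\mu_t\,dt\to\sigma$ as $T\to\infty$.
\end{theorem}

For a translation invariant $\mu$ with densities $\rho$, the specific relative entropy is
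\[
h(\mu)=\lim_{\ell\to\infty}\ell^{-d}\Ent(\mu^{\Lambda_\ell}|\nu_{\Lambda_\ell}),
\]
where $\nu_\Lambda$ has activities $z(\rho)$. By (\ref{bc}), it vanishes on $\cG_\rho$.

\begin{theorem}\label{T2}
Under {\rm(S)}, $h(\mu_t)$ decreases to zero, and every limit point belongs to $\cG_\rho$. That is, Theorem \ref{T1} holds with $\cT=\emptyset$.
\end{theorem}

\subsection{One phase or two}
In the next two statements, $t\to\infty$ without restriction under (S), and outside $\cT$ under (D).

\begin{theorem}\label{T3}
Assume that
\begin{equation}\label{low}
\rho_0\rho_1\langle\phi\rangle^2\,e^{(\rho_0+\rho_1)\langle\phi\rangle-2}<1,
\end{equation}
which holds whenever $(\rho_0+\rho_1)\langle\phi\rangle<2$. Then there is only one Gibbs state $\sigma$ with activities $z(\rho)$. It is ergodic, and $\mu_t\to\sigma$.
\end{theorem}

\begin{theorem}\label{T4}
Let $d\geq2$, and let $\phi$ be bounded below by a positive constant near the origin. There exist $c_*,\rho_*>0$, depending only on $d$ and $\phi$, such that the following holds for each $\rho$ in
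\[
\mathcal S=\big\{\rho:\ \rho_0+\rho_1>\rho_*,\ \ \min\{\rho_0,\rho_1\}>e^{-c_*(\rho_0+\rho_1)}\big\}.
\]
There are ergodic Gibbs states $\sigma^0$ and $\sigma^1$ with densities $(\rho^+,\rho^-)$ and $(\rho^-,\rho^+)$, where $\rho^++\rho^-=\rho_0+\rho_1$ and $\rho^-\le e^{-2c_*(\rho_0+\rho_1)}$, such that
\begin{equation}\label{lever}
\mu_t\to\vartheta\sigma^0+(1-\vartheta)\sigma^1,\qquad \vartheta=\frac{\rho_0-\rho^-}{\rho^+-\rho^-}\in(0,1).
\end{equation}
Moreover, under every limit point, including those along $\cT$, we have $\lim_\ell X^\ell\notin\mathcal S$ almost surely. Hence no limit point is ergodic.
\end{theorem}

\subsection{Comments}

\subsubsection{Phase separation}
Let $\mu_0$ be a Poisson state with $\rho\in\mathcal S$. By (\ref{lever}), at a late time a fixed window lies in a nearly pure phase of type $0$ with probability close to $\vartheta$, and otherwise in a nearly pure phase of type $1$. By Lemma \ref{transp} below, the mixture still looks homogeneous on the scale $t^{1/s}$. In this sense the domains grow without bound, but more slowly than $t^{1/s}$.

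\subsubsection{The kinetic equation}
Every constant pair $\rho$ is a stationary solution of the kinetic equation of \cite{BK}. The stability condition found there is $\rho_0\rho_1\langle\phi\rangle^2<1$. For $\rho_0=\rho_1$ this is exactly (\ref{low}). So at equal densities the prediction of stability is correct for the particle system itself, without any scaling limit. At unequal densities it can fail, since $\mathcal S$ contains points with $\rho_0\rho_1\langle\phi\rangle^2<1$. Condition (\ref{low}) also shows that the exponential form of the lower bound in $\mathcal S$ cannot be improved.

\subsubsection{What is not proved}
Under (D), we do not know whether $\cT$ can be removed. The obstacle is that a part of the free energy might be stored in rare regions of very high density. At intermediate densities, we do not prove that $\cG_\rho$ is a single state; this is a question about the equilibrium phase diagram. The equality $\phi_0=\phi_1$ provides detailed balance. The lower bound on $a_i$ in (D) lets a particle leave the range of a small dense cluster in one jump. With shorter jumps such a cluster can trap itself, and Lemma \ref{move} would need a different proof.

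\section{The Free Energy and Its Dissipation}\label{S4}

For a state with Palm measures $P_x^i$, define
\[
J^i_{x,y}=e^{-E_i(y,\cdot)}P_x^i,\qquad \Delta_i(x,y)=\Ent(J^i_{x,y}|J^i_{y,x}).
\]
Thus $a_i(x-y)J^i_{x,y}(d\gamma)$ is the intensity of jumps from $x$ to $y$ in the environment $\gamma$. For translation invariant $\mu$, $\Delta_i(x,y)$ depends only on $y-x$, and we set
\[
D(\mu)=\sum_i\int a_i(v)\Delta_i(0,v)\,dv .
\]
A dissipation written through Palm measures appears in \cite{JKSZ} for birth-and-death dynamics. By (\ref{hell}) and the Cauchy-Schwarz inequality, for $\chi\geq0$,
\begin{equation}\label{cs}
|J^i_{x,y}-J^i_{y,x}|(\chi)\le\big[2\Delta_i(x,y)\,(P_x^i+P_y^i)(\chi^2)\big]^{1/2}.
\end{equation}
The free energy in $\Lambda$ is $\cF_\Lambda(\mu)=\Ent(\mu^\Lambda|\pi^\Lambda)+\mu(H(\gamma_\Lambda))$. It is nonnegative, lower semicontinuous in $\mu$ and superadditive in $\Lambda$. Hence, for translation invariant $\mu$,
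\[
F(\mu):=\sup_{\ell}\ell^{-d}\cF_{\Lambda_\ell}(\mu)=\lim_{\ell\to\infty}\ell^{-d}\cF_{\Lambda_\ell}(\mu).
\]
If $k(\eta)\le C_0^{|\eta|}$ with $C_0\geq1$, then $F(\mu)\le2+2C_0\log C_0+C_0^2\langle\phi\rangle$, because $R^\Lambda\le k$.

\begin{lemma}\label{comp}
Let $\mu^j$ be translation invariant with $\sup_jF(\mu^j)<\infty$. For each bounded $\Lambda$, the measures $(\mu^j)^\Lambda$ are uniformly absolutely continuous with respect to $\pi^\Lambda$, and $N(\Lambda)$ is uniformly integrable under them. A subsequence converges on all tame functions to a translation invariant state.
\end{lemma}
\begin{proof}
The first two claims follow from the entropy inequality, since $N(\Lambda)$ has all exponential moments under $\pi$. The last one follows from the Dunford-Pettis theorem, a diagonal argument and Kolmogorov's extension theorem.
\end{proof}

\subsection{Finite systems}
For a cube $V$, let $\mu_{t,V}$ be the law of the finite system that starts from $\mu_0^V$ and in which jumps out of $V$ are suppressed. We write $V\uparrow\R^d$ for a sequence of cubes that eventually contains each bounded set.

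\begin{lemma}\label{appr}
The correlation functions $k_{t,V}$ of $\mu_{t,V}$ satisfy (\ref{ru}), and $k_{t,V}\to k_t$ almost everywhere as $V\uparrow\R^d$. The projections to bounded sets of $\mu_{t,V}$, and of its Palm measures at almost every point, converge in total variation to those for $\mu_t$.
\end{lemma}
\begin{proof}
For fixed particle numbers, the generator of the finite system is bounded. The density $R_t$ of $\mu_{t,V}$ solves the forward equation, and dropping the loss term gives $R_t(\eta)\le(C_0e^{\alpha t})^{|\eta|}$. So we may differentiate the first formula in (\ref{kR}). This gives $dk_{t,V}/dt=L_V^\Delta k_{t,V}$, where $L_V^\Delta$ is (\ref{LD}) with $a_i(x-y)$ multiplied by $\one_V(x)\one_V(y)$. Moreover,
\[
(Q_y^ik_{t,V})(\eta)=\int e^{-E_i(y,\eta\cup\xi)}R_t(\eta\cup\xi)\,\lambda(d\xi)\in[0,k_{t,V}(\eta)].
\]
Dropping the loss term again and using Gronwall's inequality yields (\ref{ru}).

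Let $\|k\|_\beta=\esssup|k(\eta)|e^{-\beta|\eta|}$. From (\ref{LD}),
\[
|(L_V^\Delta k)(\eta)|\le2\alpha|\eta|e^{\beta|\eta|}\exp(\langle\phi\rangle e^\beta)\|k\|_\beta .
\]
As in \cite{BK}, dividing $[\beta,\beta+1]$ into $m$ equal parts gives $\|(L_V^\Delta)^mk\|_{\beta+1}\le(C_\beta m)^m\|k\|_\beta$, uniformly in $V$, including $V=\R^d$. So for each $T$ there is $\tau_0>0$ such that
\[
k_{t+\tau,V}=\sum_{m\geq0}\frac{\tau^m}{m!}(L_V^\Delta)^mk_{t,V},\qquad t\le T,\quad \tau\le\tau_0,
\]
and the series converges uniformly in $V$. If $k_{t,V}\to k_t$ almost everywhere, then each term converges almost everywhere by dominated convergence. The hypothesis holds at $t=0$, so we reach any time in finitely many steps. The last claim follows from the second formula in (\ref{kR}).
\end{proof}

Put $\nabla^i_{x,y}\Phi(\gamma)=\Phi(\gamma+y^i)-\Phi(\gamma+x^i)$. Let $\Phi$ be local and change by a bounded amount when a particle is added. The forward equation for $\mu_{t,V}$, formula (\ref{palm}) and Lemma \ref{appr} give, after symmetrizing in $x$ and $y$,
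\begin{equation}\label{fp}
\frac{d}{dt}\mu_t(\Phi)=\frac12\sum_i\iint a_i(x-y)\,(J^i_{x,y}-J^i_{y,x})(\nabla^i_{x,y}\Phi)\,dx\,dy
\end{equation}
in the time-integrated sense. Here $J^i_{x,y}$ corresponds to $\mu_t$. By truncation, (\ref{fp}) extends to Lipschitz functions of $\sum_i\sum_{x\in\gamma_i}g(x)$ with bounded integrable $g$. For $\Phi=N_i(\Lambda)$ the right-hand side vanishes by translation invariance. So $\mu_t$ has densities $\rho$ for all $t$.

\subsection{Dissipation and transport}

\begin{proposition}\label{diss}
The function $F(\mu_t)$ is nonincreasing, and $\int_0^\infty D(\mu_t)\,dt\le F(\mu_0)$.
\end{proposition}
\begin{proof}
For fixed particle numbers, the finite system is reversible with respect to $e^{-H}\lambda$, and its density $f_t=e^HR_t$ is bounded. Denote its Dirichlet form by $\mathcal E$. Summing over the particle numbers, for $f=e^HR$ we have
\begin{equation}\label{dir}
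\mathcal E(f,\log f)=\sum_i\iint_{V^2}a_i(x-y)\Delta_i(x,y)\,dx\,dy .
\end{equation}
Indeed, $J^i_{x,y}$ has density $e^{-E_i(x,\eta)-E_i(y,\eta)-H(\eta)}f(\eta+x^i)$. Also, $\cF_V(\mu_{t,V})=2|V|+\int f_t\log f_t\,e^{-H}d\lambda$. We differentiate the integral of $(f_t+\varepsilon)\log(f_t+\varepsilon)$ for fixed particle numbers, let $\varepsilon\downarrow0$, and sum. This gives
\begin{equation}\label{fin}
\cF_V(\mu_{t,V})+\int_0^t\sum_i\iint_{V^2}a_i\Delta_i^{\tau,V}dx\,dy\,d\tau\le\cF_V(\mu_0)\le|V|F(\mu_0),
\end{equation}
where $\Delta_i^{\tau,V}$ corresponds to $\mu_{\tau,V}$.

Fix $\ell$, and for $V\supset\Lambda_\ell$ put
\[
\Xi(V)=\cF_{\Lambda_\ell}(\mu_{t,V})+\int_0^t\sum_i\int_{\Lambda_\ell}\int_Va_i\Delta_i^{\tau,V}dy\,dx\,d\tau .
\]
By Lemma \ref{appr}, lower semicontinuity and Fatou's lemma,
\[
\liminf_{V\uparrow\R^d}\Xi(V)\geq\cF_{\Lambda_\ell}(\mu_t)+\ell^d\int_0^tD(\mu_\tau)\,d\tau .
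\]
Now apply (\ref{fin}) to $\Lambda_{n\ell}$, divided into $n^d$ cubes of side $\ell$. Superadditivity and the translation invariance of $\mu_0$ give
\[
\int_{(0,1)^d}\Xi\big(\Lambda_{n\ell}-\ell\lfloor nu\rfloor\big)\,du\le\ell^dF(\mu_0).
\]
For each $u$, these cubes exhaust $\R^d$ as $n\to\infty$. Using Fatou's lemma once more and taking the supremum over $\ell$, we get $F(\mu_t)+\int_0^tD(\mu_\tau)d\tau\le F(\mu_0)$. Only translation invariance and the sub-Poissonian bound were used, so any $\mu_\tau$ may serve as the initial state.
\end{proof}

\begin{lemma}\label{transp}
With $\ell=t^{1/s}$, we have $\mu_t(|X^\ell-\rho|)\to0$ as $t\to\infty$.
\end{lemma}
\begin{proof}
For $\Phi=|X_i^\ell-\rho_i|$ we have $|\nabla^i_{x,x+v}\Phi|\le\ell^{-d}|\one_{\Lambda_\ell}(x)-\one_{\Lambda_\ell}(x+v)|$. The integral of this bound over $x$ is at most $C\min\{1,|v|/\ell\}$. By (\ref{fp}), (\ref{cs}) and (\ref{sig}),
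\[
\mu_t(\Phi)\le\mu_0(\Phi)+C\ell^{-s/2}\int_0^t\sqrt{D(\mu_\tau)}\,d\tau .
\]
The first term tends to zero by homogeneity. The integral is $o(\sqrt t)$, since its part over $[T,t]$ is at most $(t\int_T^\infty D(\mu_\tau)d\tau)^{1/2}$.
\end{proof}

\section{The Proof of Theorem \ref{T1}}\label{S5}

In the next two lemmas, $\mu^j$ are translation invariant states with densities $\rho$, and
\begin{equation}\label{hyp}
\sup_jF(\mu^j)<\infty,\qquad \ell_j\to\infty,\qquad \ell_j^sD(\mu^j)\to0 .
\end{equation}
We often drop the index $j$. By $\|\cdot\|$ we denote the total variation norm.

\subsection{Moving a particle}

\begin{lemma}\label{move}
Under (\ref{hyp}), for $i=0,1$,
\[
\lim_{j\to\infty}\ell^{-2d}\iint_{\Lambda_\ell^2}\|J^i_{x,y}-J^i_{y,x}\|\,dx\,dy=0 .
\]
\end{lemma}
\begin{proof}
Under (S), the mean of $\Delta_i(x,y)$ over $\Lambda_\ell^2$ is at most $C\ell^sD$, and (\ref{cs}) gives the claim. Assume (D), and fix $\delta>0$ such that $a_i(x)\geq a_*$ for $|x|\le r_\phi+3\delta$.

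\emph{Step 1: a chain of jumps.} Let $|v|\le\sqrt d\,\ell$ and $m=\lceil\sqrt d\,\ell/\delta\rceil$. For $0\le k\le m$, let $b_k$ and $B_k$ be the closed balls with center $kv/m$ and radii $\delta$ and $r_\phi+\delta$. Put
\[
n_k=N(B_k),\qquad S_k=\sum_{l=0}^ke^{2\bar\phi n_l}.
\]
For $y\in b_k$ we have $E_i(y,\cdot)\le\bar\phi n_k$. The sum $S_k$ plays the role of the resistance of the first $k$ links.

Fix $i$ and points $y_k\in b_k$, $x_k\in B_k$. Let $\kappa$ be the sum of the measures $P_x^i$ over these finitely many points. Write $p_x=dP_x^i/d\kappa$, $E(x)=E_i(x,\cdot)$, and
\[
u_x=\sqrt{p_x}\,e^{E(x)/2},\qquad \epsilon(x,y)=e^{-(E(x)+E(y))/2}|u_x-u_y| .
\]
Then $\kappa(\epsilon(x,y)^2)$ is the squared Hellinger distance between $J^i_{x,y}$ and $J^i_{y,x}$, and so is at most $\Delta_i(x,y)$. Set
\[
\Sigma=\sum_{k=1}^m\big[\epsilon(y_k,y_{k-1})^2+\epsilon(x_k,y_{k-1})^2\big].
\]
Since $\sum_{l=1}^ke^{\bar\phi(n_l+n_{l-1})}\le S_k$, the Cauchy-Schwarz inequality gives
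\begin{equation}\label{chain}
|u_{y_k}-u_{y_0}|\le\sqrt{S_k\Sigma}.
\end{equation}
Consequently, for $k\geq1$,
\begin{equation}\label{back}
\sqrt{p_{x_k}}\le u_{y_{k-1}}+e^{E(y_{k-1})/2}\epsilon(x_k,y_{k-1})\le u_{y_0}+2\sqrt{S_{k-1}\Sigma}.
\end{equation}
It is essential that only $S_{k-1}$ appears here. Let $\mathsf E$ denote the average over independent uniform choices of all the points. The pairs entering $\Sigma$ are at distance at most $r_\phi+3\delta$. Hence
\begin{equation}\label{Sig}
\mathsf E\,\kappa(\Sigma)\le CmD .
\end{equation}

\emph{Step 2: the resistance is of order $m$.} Fix $M>0$ and $A>4e^{2\bar\phi M}$. For $1\le k\le m$, define the weights
\[
w_k=\frac{\one\{n_0\le M\}}{Am}\,\min\big\{e^{2\bar\phi n_k},\,(Am-S_{k-1})_+\big\}.
\]
Their sum is at most $1$. Adding a particle raises $n_k$ by at most one and does not lower $n_0$ or $S_{k-1}$. Thus $w_k(\gamma+x^i)\le e^{2\bar\phi}w_k(\gamma)$, and (\ref{palm}) gives
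\[
\mu\Big(\sum_kn_kw_k\Big)\le e^{2\bar\phi}\sum_i\sum_k\int_{B_k}P_x^i(w_k)\,dx= C\sum_i\mathsf E\,\kappa\Big(\sum_kw_kp_{x_k}\Big).
\]
Where $w_k>0$, we have $n_0\le M$ and $S_{k-1}<Am$. There (\ref{back}) yields $p_{x_k}\le2e^{\bar\phi M}p_{y_0}+8Am\Sigma$, a bound independent of $k$. By (\ref{Sig}),
\[
\mu\Big(\sum_kn_kw_k\Big)\le C\big(e^{\bar\phi M}+Am^2D\big).
\]
On the event $\{n_0\le M,\ S_m\geq Am\}$, the weights add up to $1-S_0/(Am)\geq3/4$. The indices with $e^{2\bar\phi n_k}\le A/4$ carry weight at most $1/4$. So $\sum_kn_kw_k\geq\log(A/4)/(4\bar\phi)$ on this event. Therefore
\[
\mu(S_m\geq Am)\le\frac CM+\frac{C(e^{\bar\phi M}+Am^2D)}{\log(A/4)} .
\]
Since $m^2D\to0$ and $M$ is arbitrary,
\begin{equation}\label{res}
\lim_{A\to\infty}\limsup_{j\to\infty}\ \sup_{|v|\le\sqrt d\,\ell}\mu(S_m\geq Am)=0 .
\end{equation}

\emph{Step 3: conclusion.} The density of $|J^i_{y_0,y_m}-J^i_{y_m,y_0}|$ with respect to $\kappa$ is at most $\epsilon(y_0,y_m)(\sqrt{p_{y_0}}+\sqrt{p_{y_m}})$. On $\{S_m<Am\}$ we have $\epsilon(y_0,y_m)\le\sqrt{Am\Sigma}$ by (\ref{chain}). On the increasing event $\{S_m\geq Am\}$ we bound the density by $p_{y_0}+p_{y_m}$ and use (\ref{palm}). This gives
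\[
\mathsf E\,\|J^i_{y_0,y_m}-J^i_{y_m,y_0}\|\le C\sqrt{Am^2D}+C\mu(n_0+n_m;\,S_m\geq Am).
\]
By (\ref{res}) and Lemma \ref{comp}, the left-hand side tends to zero uniformly in $v$. By translation invariance, the claim thus holds if $x$ and $y$ are given independent uniform displacements in the ball of radius $\delta$. These displacements change the uniform law on $\Lambda_\ell^2$ by $O(1/\ell)$ in total variation, and the integrand is at most $2\rho_i$.
\end{proof}

\subsection{The identification lemma}

\begin{lemma}\label{ident}
Assume (\ref{hyp}), and let $\mu^j\to\mu^\infty$. Then
\[
\mu^\infty=\int\sigma_\zeta\,\Pi(d\zeta),\qquad \zeta=(r,w)\in[0,\infty)^2\times(0,1]^2,
\]
where $\sigma_\zeta$ is a translation invariant Gibbs state with densities $r$ and activities $r_i/w_i$. The law of $r$ under $\Pi$ is a weak limit of a subsequence of the laws of $X^{\ell_j}$ under $\mu^j$.
\end{lemma}
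\begin{proof}
We measure the activities by Widom's insertion formula \cite{W}. For a bounded local $G$ and a type $i$, set
\begin{gather*}
\bar A_G=\ell^{-d}\sum_{x\in\gamma_i\cap\Lambda_\ell}G\big(\theta_x(\gamma-x^i)\big),\\
\bar B_G=\ell^{-d}\int_{\Lambda_\ell}e^{-E_i(x,\gamma)}G(\theta_x\gamma)\,dx .
\end{gather*}
For $G=1$ the first average is $X_i^\ell$; call the second one $W_i$. Put $Y=(X_0^\ell,X_1^\ell,W_0,W_1)$. Adding a particle changes $Y$ by at most $C\ell^{-d}$.

Let $\psi$ be Lipschitz with compact support in $\R^4$. By (\ref{palm}),
\begin{align*}
\mu\big(\psi(Y)W_i\bar A_G\big)&=\ell^{-2d}\iint_{\Lambda_\ell^2}J^i_{x,y}\big[\psi(Y(\gamma+x^i))\,G(\theta_x\gamma)\big]dx\,dy,\\
\mu\big(\psi(Y)X_i^\ell\bar B_G\big)&=\ell^{-2d}\iint_{\Lambda_\ell^2}J^i_{y,x}\big[\psi(Y(\gamma+y^i))\,G(\theta_x(\gamma+y^i))\big]dx\,dy .
\end{align*}
When $|x-y|$ exceeds a constant depending on $G$, the two functions in brackets differ by $O(\ell^{-d})$. So Lemma \ref{move} gives
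\begin{equation}\label{exch}
\mu^j\big(\psi(Y)[W_i\bar A_G-X_i^\ell\bar B_G]\big)\to0 .
\end{equation}

Let $\gamma$ have law $\mu^j$, and let $v$ be independent and uniform in $\Lambda_\ell$. The pairs $(\theta_v\gamma,Y(\gamma))$ are tight, with configurations viewed as counting measures in the vague topology. Along a subsequence their laws converge weakly to a measure $\sigma_\zeta(d\gamma)\Pi(d\zeta)$ with first marginal $\mu^\infty$. The first marginals along the sequence are $\mu^j$. By Lemma \ref{comp}, the convergence therefore extends to products of a tame function of $\gamma$ and $\psi(\zeta)$: truncate the tame function, and approximate it in $L^1(\pi)$ by bounded continuous local functions. A fixed shift of the first component changes the law of the pair by $O(1/\ell)$ in total variation. Hence $\sigma_\zeta$ is translation invariant for $\Pi$-almost all $\zeta$.

Consider the tame functions
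\[
A_G=\sum_{x\in\gamma_i\cap\Lambda_1}G\big(\theta_x(\gamma-x^i)\big),\qquad B_G=e^{-E_i(0,\cdot)}G .
\]
The average of $B_G\circ\theta_v$ over $v$ is $\bar B_G$. That of $A_G\circ\theta_v$ differs from $\bar A_G$ by $O(1/\ell)$ in $L^1(\mu^j)$. Thus
\[
\mu^j\big(\psi(Y)\bar A_G\big)\to\int\psi(\zeta)\sigma_\zeta(A_G)\,\Pi(d\zeta),
\]
and likewise for $B_G$. Taking $G=1$ shows that, for almost all $\zeta$, the state $\sigma_\zeta$ has densities $r$, and $w_i=\sigma_\zeta(e^{-E_i(0,\cdot)})>0$. Then (\ref{exch}) gives $w_i\sigma_\zeta(A_G)=r_i\sigma_\zeta(B_G)$ for almost all $\zeta$ and all $G$ in a countable measure-determining family. This is (\ref{gnz}) with $z_i=r_i/w_i$.
\end{proof}

\subsection{The choice of times}

\begin{proof}[Proof of Theorem \ref{T1}]
Compactness and the value of the limiting densities follow from Proposition \ref{diss} and Lemma \ref{comp}. Let $\mu_{t_j}$ converge, with $t_j\to\infty$. Put $\varepsilon_j=j^{-1}+(\int_{t_j}^\infty D(\mu_t)dt)^{1/2}$. There is $\tau_j\in[t_j,t_j+\varepsilon_j]$ with $D(\mu_{\tau_j})\le\varepsilon_j$. By (\ref{fp}), $t\mapsto\mu_t(G)$ is uniformly Lipschitz for bounded local $G$, so $\mu_{\tau_j}$ has the same limit. Lemma \ref{ident} with $\ell_j=\varepsilon_j^{-1/4}$ proves (a).

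For (b), choose a positive nondecreasing function $f(t)\to\infty$ such that $\int_0^\infty f(t)D(\mu_t)dt<\infty$, and set
\[
\cT=\{t\geq1:\ tf(t)D(\mu_t)>1\}.
\]
Then $\int_\cT dt/t<\infty$, and $tD(\mu_t)\to0$ outside $\cT$. Suppose now that
\begin{equation}\label{good}
t_j\to\infty,\qquad t_jD(\mu_{t_j})\to0,\qquad \mu_{t_j}\to\mu^\infty .
\end{equation}
Apply Lemma \ref{ident} with $\ell_j=t_j^{1/s}$. By Lemma \ref{transp}, $r=\rho$ for $\Pi$-almost all $\zeta$. So almost all $\sigma_\zeta$ lie in $\cG_\rho$ and have the same activities $z(\rho)$. Since (\ref{gnz}) is linear for fixed $z$, we get $\mu^\infty\in\cG_\rho$. Finally, $|\cT\cap[0,T]|/T\to0$ by dominated convergence, which gives the statement on time averages.
\end{proof}

\section{The Proof of Theorem \ref{T2}}\label{S6}

Here (S) is assumed. We show that a particle in a dense region carries free energy $O(\log t)$, while along suitable times only a fraction $o(1/\log t)$ of the particles lies in such regions.

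\subsection{A priori bounds}
For $\ell\geq1$, put $g_\ell(x)=(1+|x|/\ell)^{-d-s}$ and $m_\ell(v)=\min\{1,|v|/\ell\}$. Then
\begin{gather}
|g_\ell(x)-g_\ell(y)|\le Cm_\ell(x-y)\big(g_\ell(x)+g_\ell(y)\big),\label{g1}\\
\int a_i(x-y)m_\ell(x-y)^q\big(g_\ell(x)+g_\ell(y)\big)dy\le C\ell^{-qs/2}g_\ell(x),\quad q=1,2.\label{g2}
\end{gather}
The first bound holds because $|\nabla\log g_\ell|\le C/\ell$. For the part $|x-y|\le\ell$ of the second, use $g_\ell(y)\le Cg_\ell(x)$ and (\ref{sig}), with the Cauchy-Schwarz inequality if $q=1$. For the remaining part, use $a_i(x-y)\le C\ell^{-d-s}g_\ell(x-y)$ and $g_\ell*g_\ell\le C\ell^dg_\ell$.

\begin{lemma}\label{apr}
Let $t\geq2$. Then $k_t(\eta)\le t^{C|\eta|}$. For each cube $Q$ and each local event $\mathcal B$,
\[
\mu_t\big(H(\gamma_Q);\mathcal B\big)\le C\log t\ \mu_t\big(N(Q);\mathcal B\big)+C_Q\big(t^{-1}+\mu_t(\mathcal B)^{1/2}\big).
\]
\end{lemma}
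\begin{proof}
By Lemma \ref{appr}, it suffices to prove both bounds for the finite systems, uniformly in $V$. Let $\ell=t^{2/s}$. For a bounded integrable $f\geq0$, put $\tilde f=f+t\,g_\ell*f$. By (\ref{g1}), (\ref{g2}) and $a_i\le Cg_\ell$,
\[
\int a_i(x-y)\big(\tilde f(y)-\tilde f(x)\big)_+dy\le C(g_\ell*f)(x)\le\frac Ct\tilde f(x).
\]
Given such functions $f_1,\dots,f_n$, let $\Phi(\gamma)$ be the sum of $\tilde f_1(x_1)\cdots\tilde f_n(x_n)$ over all $n$-tuples of distinct particles of prescribed types. The generator applied to $\Phi$ is at most $Cn\Phi/t$. So, for $\tau\le t$,
\[
\int k_{\tau,V}\prod_lf_l(x_l)\,dx_l\le\mu_{\tau,V}(\Phi)\le e^{Cn}\mu_0(\Phi)\le(Ct\ell^d)^n\prod_l\|f_l\|_{L^1}.
\]
This gives the first bound, at all times $\tau\le t$.

Call $E_i(y,\gamma)$ the energy of a jump to $y$. Consider a pair of particles in $Q$ at time $t$. If at least one of them has jumped, their interaction is a part of the energy of the last jump made by either of them. Hence, for $A\geq1$, the value of $H(\gamma_Q)$ at time $t$ is at most the sum of three terms: $AN(Q)$, the initial value of $H(\gamma_Q)$, and the total energy of those jumps into $Q$ whose energy exceeds $A$. The second term has second moment at most $C_Q$. A jump of energy $E$ has rate $a_ie^{-E}$, so the mean of the third term is at most $C|Q|t^{C+1}Ae^{-A}$. Take $A$ to be a large multiple of $\log t$.
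\end{proof}

\subsection{Dense regions}
For $t\geq3$, set
\[
\varepsilon(t)=tD(\mu_t)+\frac1t\Big(\int_0^t\sqrt{D(\mu_\tau)}\,d\tau\Big)^2+(\log t)^{-3/2},\qquad M(t)=\varepsilon(t)^{-1/4}.
\]
By Proposition \ref{diss} and Hardy's inequality, $\int_3^\infty\varepsilon(t)\,dt/t<\infty$. Since $\int_3^\infty dt/(t\log t)=\infty$, there are $t_j\to\infty$ with
\begin{equation}\label{tj}
\varepsilon(t_j)\log t_j\to0 .
\end{equation}
Passing to a subsequence, we may assume (\ref{good}). Thus $\mu_{t_j}\to\mu^\infty\in\cG_\rho$.

\begin{lemma}\label{dense}
Let $\widetilde Q$ be a fixed cube and $N=N(\widetilde Q)$. Then
\[
\limsup_{j\to\infty}\mu_{t_j}\big(N\min\{N,M(t_j)\}^4\big)<\infty .
\]
\end{lemma}
\begin{proof}
Constants may depend on $\widetilde Q$ here. Let $t=t_j$ be large, $\varepsilon=\varepsilon(t)$, $M=M(t)$ and $\ell=t^{1/s}$. Put $U=\ell^{-d}\sum_i\sum_{x\in\gamma_i}g_\ell(x)$.

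\emph{The scale $\ell$.} Since $\mu_0$ is sub-Poissonian, $\mu_0(\exp(\ell^dU))\le\exp(C_1\ell^d)$ for some $C_1\geq1$. Let $\psi(r)=(\sqrt r-\sqrt{C_1})_+^2$. Then $\psi(r)\le(r-C_1)_+$, so $\mu_0(\psi(U))\le\ell^{-d}$. The derivative $\psi'$ is bounded, nondecreasing and $1$-Lipschitz, and $r\psi'(r)^2=\psi(r)$. With $\chi=\psi'(U)+\ell^{-d}$,
\[
|\nabla^i_{x,y}\psi(U)|\le\ell^{-d}|g_\ell(x)-g_\ell(y)|\,\chi .
\]
We insert this in (\ref{fp}), use (\ref{cs}) and (\ref{g1}), and apply the Cauchy-Schwarz inequality with weight $a_i(x-y)\ell^{-d}(g_\ell(x)+g_\ell(y))$. By (\ref{g2}), and since $\chi$ is increasing,
\begin{align*}
\Big|\frac d{d\tau}\mu_\tau(\psi(U))\Big|^2&\le CD(\mu_\tau)\,\ell^{-s-d}\sum_i\int g_\ell(x)P_x^i(\chi^2)\,dx\\
&\le\frac CtD(\mu_\tau)\,\mu_\tau(U\chi^2)\le\frac CtD(\mu_\tau)\big[\mu_\tau(\psi(U))+\ell^{-d}\big].
\end{align*}
Integration gives $\mu_t(\psi(U))\le C\varepsilon$, and hence $\mu_t(U;U>4C_1)\le C\varepsilon$.

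For $v\in\Lambda_\ell$ we have $U\circ\theta_v\le CU$, and the average of $N\circ\theta_v$ over $v\in\Lambda_\ell$ is at most $CU$. Let $\mathcal A=\{U\le C_2\}$, with $C_2$ large. Translation invariance gives
\begin{equation}\label{Ac}
\mu_t(N;\mathcal A^c)\le C\mu_t(U;U>4C_1)\le C\varepsilon .
\end{equation}

\emph{The scale $1$.} Let $G=\one_{\mathcal A}\min\{N+1,M\}^4$. By (\ref{hell}) and the inequality $u\le2v+2(\sqrt u-\sqrt v)^2$,
\[
J^i_{x,y}(G)\le2P_y^i(G)+2M^4\Delta_i(x,y).
\]
Fix $x\in\widetilde Q$ and average over $y\in\Lambda_\ell$. On $\mathcal A$, the mean of $e^{-E_i(y,\cdot)}$ is at least $e^{-CU}\geq c$ by Jensen's inequality. The mean of $M^4\Delta_i(x,y)$ is at most $CM^4tD(\mu_t)\le C$. If $\gamma-y^i\in\mathcal A$, then $\gamma$ has at most $C\ell^d$ particles in $\Lambda_\ell$. So (\ref{palm}) gives
\[
P_x^i(G)\le C+C\mu_t\big(\min\{N,M\}^4\big).
\]
We integrate over $x\in\widetilde Q$ and sum over $i$. As $\mathcal A$ is a decreasing event, the left-hand side becomes at least $\mu_t(N\min\{N,M\}^4;\mathcal A)$. Together with (\ref{Ac}) and $M^4\varepsilon=1$, this yields
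\[
\mu_t\big(N\min\{N,M\}^4\big)\le C+C\mu_t\big(\min\{N,M\}^4\big).
\]
The part of the last term where $N>2C$ is at most half of the left-hand side. The remaining part is bounded.
\end{proof}

\subsection{The relative entropy}

\begin{proof}[Proof of Theorem \ref{T2}]
Let $z=z(\rho)$ and $u_i=\log z_i$. For translation invariant states with densities $\rho$, we have $h=F-2-u\cdot\rho+p(u)$. So $h(\mu_t)$ is nonincreasing, and for the first claim it suffices to show that $h(\mu_{t_j})\to0$.

Fix $b>r_\phi+2$, and let $t=t_j$, $\mu=\mu_t$ and $M=M(t)\geq1$. Divide $\Lambda=\Lambda_{mb}$ into $m^d$ cubes $Q$ of side $b$. Let $\widetilde Q$ be the concentric cube of side $3b$, and let $\nu$ be the product of the measures $\nu_Q$. The energy density of $\mu$ is at most $F(\mu_0)$. So the mean interaction between different cubes is at most $Cm^db^{d-1}$. Since $Z_\Lambda\le\prod_QZ_Q$,
\begin{equation}\label{prod}
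\Ent(\mu^\Lambda|\nu_\Lambda)\le\Ent(\mu^\Lambda|\nu)+Cm^db^{d-1}.
\end{equation}

Put $\mathbf n_Q=(N_0(Q),N_1(Q))$. Call $Q$ \emph{regular} if $\widetilde Q\subset\Lambda$ and $N(\widetilde Q)\le M$. We apply the chain rule to $\Ent(\mu^\Lambda|\nu)$, revealing first all the numbers $\mathbf n_Q$ and the configuration $\eta$ in the irregular cubes. By Lemma \ref{apr}, these data have density at most $t^{C|\eta|}$ under $\mu$, with respect to counting measure times $\lambda$. Their relative entropy is therefore at most
\begin{equation}\label{first}
\mu\Big(\sum_{Q\ \mathrm{regular}}\log\frac1{\nu_Q(\mathbf n_Q)}+\sum_{Q\ \mathrm{irregular}}\big[CN(Q)\log t+H(\gamma_Q)+Cb^d\big]\Big).
\end{equation}
Here $\nu_Q(\mathbf n)$ is the probability of the particle numbers $\mathbf n$.

Given these data, $\nu$ is a product measure. Let $\mu_Q^*$ be the conditional law of $\gamma_Q$ given $\mathbf n_Q$ and $\gamma_{\Lambda\setminus Q}$. By the subadditivity of entropy \cite[Chapter 4]{BLM}, the second term of the chain rule is at most the mean of the sum of $\Ent(\mu_Q^*|\nu_Q(\cdot|\mathbf n_Q))$ over regular $Q$. By (\ref{bc}),
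\begin{multline}\label{second}
\Ent\big(\mu_Q^*|\nu_Q(\cdot|\mathbf n_Q)\big)+\log\frac1{\nu_Q(\mathbf n_Q)}\\
\le\Ent\big(\mu_Q^*|\nu_Q^\gamma(\cdot|\mathbf n_Q)\big)+\log\frac1{\nu_Q^\gamma(\mathbf n_Q)}+Cb^{d-1}.
\end{multline}

To bound the entropy on the right, label the particles in $Q$. Under the uniform product measure, the entropy of a density $f$ is at most the sum over the particles of the mean conditional covariances of $f$ and $\log f$. This follows from subadditivity and Jensen's inequality. For regular $Q$, the density of $\nu_Q^\gamma(\cdot|\mathbf n_Q)$ with respect to the uniform measure lies between $e^{-\bar\phi M^2}$ and $e^{\bar\phi M^2}$. The rates of jumps within $Q$ are at least $c_be^{-\bar\phi M}$. By the Holley-Stroock comparison \cite{HS}, the entropy in question is at most $C_be^{3\bar\phi M^2}\mathcal E_Q(f,\log f)$. Here $f$ is the density of $\mu_Q^*$ with respect to $\nu_Q^\gamma(\cdot|\mathbf n_Q)$, and $\mathcal E_Q$ is the Dirichlet form of the jumps within $Q$. The $\mu$-mean of $\mathcal E_Q(f,\log f)$ is the right-hand side of (\ref{dir}), integrated over $Q^2$ and computed for the projections to $\Lambda$. It is thus at most $b^dD(\mu)$.

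We combine this with (\ref{prod})--(\ref{second}), divide by $m^d$ and let $m\to\infty$. With $Q=\Lambda_b$ and $N=N(\widetilde Q)$, we obtain
\begin{align*}
b^dh(\mu_t)\le{}&Cb^{d-1}+\mu_t\Big(\log\frac1{\nu_Q^\gamma(\mathbf n_Q)};N\le M\Big)+C_be^{3\bar\phi M^2}D(\mu_t)\\
&+\mu_t\big(C_bN\log t+H(\gamma_Q);N>M\big).
\end{align*}
Now let $j\to\infty$. The third term tends to zero, as $M^2\le(\log t)^{3/4}$ and $tD(\mu_t)\to0$. Lemma \ref{dense} gives $\mu_t(N;N>M)\le C_b\varepsilon(t)$. So the fourth term tends to zero by (\ref{tj}) and Lemma \ref{apr}. The integrand in the second term is local and at most $C_b(1+N^2)$, and $\mu_t(N^5;N\le M)$ stays bounded by Lemma \ref{dense}. So this term tends to $\mu^\infty(-\log\nu_Q^\gamma(\mathbf n_Q))$. Since $\mu^\infty$ is Gibbs with activities $z$, this is a conditional Shannon entropy of $\mathbf n_Q$. It is at most $\sum_i[1+\log(1+\rho_ib^d)]$. Hence
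\[
\limsup_jh(\mu_{t_j})\le Cb^{-1}+Cb^{-d}\log b,
\]
and $b$ is arbitrary. Thus $h(\mu_t)\to0$.

Let $\mu$ be any limit point. By lower semicontinuity, $h(\mu)=0$. By the proof of Theorem \ref{T1}(a), $\mu=\int\sigma_\zeta\Pi(d\zeta)$ as in Lemma \ref{ident}. For $v\in\R^2$ and $\Lambda=\Lambda_\ell$, the entropy inequality gives
\[
\mu\Big(\big[\ell^dv\cdot X^\ell-\log Z_\Lambda(u+v)+\log Z_\Lambda(u)\big]_+\Big)\le\Ent(\mu^\Lambda|\nu_\Lambda)+\log2 .
\]
Apply Jensen's inequality to each $\sigma_\zeta$, divide by $\ell^d$ and let $\ell\to\infty$. We get $v\cdot r\le p(u+v)-p(u)$ for $\Pi$-almost all $\zeta$. Taking rational $v$, we see that $r$ is almost surely a subgradient of $p$ at $u$. As $p$ is strictly convex and nondecreasing in each variable, $r_i>0$. By Lemma \ref{conv}, $\sigma_\zeta$ then has activities $z$. Hence $\mu\in\cG_\rho$.
\end{proof}

\section{The Proof of Theorems \ref{T3} and \ref{T4}}\label{S7}

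It remains to describe $\cG_\rho$. We adapt known equilibrium arguments, and include the proofs because we need statements for soft repulsion and prescribed densities.

\subsection{Low density}

\begin{proof}[Proof of Theorem \ref{T3}]
Let $z=z(\rho)$. By (\ref{gnz}) and Jensen's inequality, $z_i\le\rho_ie^{\rho_{1-i}\langle\phi\rangle}$. So (\ref{low}) implies $z_0z_1\langle\phi\rangle^2<e^2$. We deduce uniqueness by a two-type version of the recursion of Michelen and Perkins \cite{MP}.

Consider activity functions $\mathbf z_i:\R^d\to[0,z_i]$ with bounded support. Let $Z(\mathbf z)$ be the partition function and $\varrho_i(x;\mathbf z)$ the one-point correlation function. Given $i$ and $x$, let $\mathbf z^\tau$ be obtained by multiplying $\mathbf z_{1-i}$ by $e^{-\tau\phi(x-\cdot)}$. Then
\[
\varrho_i(x;\mathbf z)=\mathbf z_i(x)\frac{Z(\mathbf z^1)}{Z(\mathbf z^0)}=\mathbf z_i(x)\exp\Big(-\int_0^1\!\!\int\phi(x-y)\varrho_{1-i}(y;\mathbf z^\tau)\,dy\,d\tau\Big).
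\]
Let $\delta_i(m)$ be the supremum of $|\varrho_i(x;\mathbf z)^{1/2}-\varrho_i(x;\mathbf z')^{1/2}|$ over all $x$ and all $\mathbf z,\mathbf z'$ that agree within distance $mr_\phi$ of $x$. The double integral is the squared $L^2$-norm of $\varrho_{1-i}^{1/2}$ for a measure of mass $\langle\phi\rangle$. The function $e^{-r^2/2}$ has Lipschitz constant $e^{-1/2}$. Thus
\[
\delta_i(m+1)\le(z_i\langle\phi\rangle/e)^{1/2}\,\delta_{1-i}(m),
\]
and so $\delta_i(m)\to0$.

The correlation function of $\nu_\Lambda^\omega$ at $\eta$ is a product of $|\eta|$ one-point functions. In each factor, the activities are multiplied by the Boltzmann factors of $\omega_{\Lambda^c}$ and of the preceding points of $\eta$. Hence its dependence on $\omega$ vanishes uniformly as $\Lambda\uparrow\R^d$. All Gibbs states with activities $z$ thus have the same correlation function, and they coincide. A unique Gibbs state is tail trivial, hence ergodic. Theorems \ref{T1} and \ref{T2} complete the proof.
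\end{proof}

\subsection{High density}
Let $z_0=z_1=z$ be large. Constants now depend only on $d$ and $\phi$. We follow the random-cluster approach of \cite{CCK,GH}; for the hard-core model see also \cite{BKL,DH}. We use the following comparison theorem \cite{GK}. If two point processes in a bounded set have positive densities, and their conditional intensities satisfy $\lambda_1(x,\xi)\le\lambda_2(x,\xi')$ whenever $\xi\subset\xi'$, then the first process is stochastically smaller than the second.

Divide $\R^d$ into \emph{blocks} of side $3r_\phi$, indexed by $\mathbb Z^d$. Blocks that touch are $*$-adjacent, and $\hat q$ is the union of $q$ and the blocks $*$-adjacent to it. A block $q$ is \emph{good of type $i$} if it contains a particle of type $i$ and $\hat q$ contains no particle of type $1-i$. All other blocks are \emph{bad}. Good blocks that are $*$-adjacent have the same type. A \emph{contour} is a $*$-connected component of the set of bad blocks.

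\begin{lemma}\label{pei}
For large $z$, in every translation invariant Gibbs state $\sigma$, a given block belongs to a contour of at least $k$ blocks with probability at most $e^{-czk}$.
\end{lemma}
\begin{proof}
Let $\Lambda$ be a cube of side $\ell$ made of blocks. Call $q$ inner if $\hat q\subset\Lambda$. We first show that, for each set $A$ of inner blocks,
\begin{equation}\label{bad}
\nu_\Lambda(\text{all blocks of }A\text{ are bad})\le e^{-cz|A|}.
\end{equation}
Divide the blocks into cubic \emph{cells}, so small that $\phi(x-y)\geq\phi_*>0$ for $x,y$ in equal or touching cells. Given $\omega=\gamma_0\cup\gamma_1$, the types form a ferromagnetic Ising model without field. In the Edwards-Sokal coupling \cite{Gr}, they are constant on the clusters of a random graph on $\omega$. This graph dominates the one in which points of equal or touching cells are joined independently with probability $p_*=(1-e^{-\phi_*})/2$. An Erd\H os-R\'enyi graph with $n\geq1$ vertices and edge probability $p_*$ is connected with probability at least $\max\{c,1-Ce^{-cn}\}$.

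Thus, given $\omega$, all particles of a cell have type $0$ with probability at least $c$. By the FKG inequality, the same holds, with a smaller $c$, for all particles within distance $r_\phi$ of a point $x$. The conditional intensity of $\omega$ is therefore
\[
z\,\nu_\Lambda\big(e^{-E_0(x,\cdot)}+e^{-E_1(x,\cdot)}\,\big|\,\omega\big)\geq cz .
\]
So $\omega$ dominates a Poisson process of intensity $cz$. Call a cell \emph{sparse} if it contains fewer than half of the mean number of points of that process.

If $q$ is bad, then either $\hat q$ contains a sparse cell, or it does not and the graph on the union of two touching cells of $\hat q$ is disconnected. Choose $A'\subset A$ with $|A'|\geq3^{-d}|A|$ and with disjoint sets $\hat q$. Prescribe one of the two alternatives for each $q\in A'$. By the two dominations, the outcome has probability at most $(Ce^{-cz})^{|A'|}$. Summing over the $2^{|A'|}$ prescriptions gives (\ref{bad}).

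Let $K$ count the blocks that lie in a $*$-connected set of at least $k$ bad inner blocks. At most $C^n$ $*$-connected sets of $n$ blocks contain a given block. Summing (\ref{bad}) over families of disjoint $*$-connected sets gives
\[
\log\nu_\Lambda(e^K)\le C\ell^d\sum_{n\geq k}(Ce^{1-cz})^n .
\]
By Jensen's inequality and (\ref{bc}), $\sigma(K)\le Cz\ell^{d-1}+\log\nu_\Lambda(e^K)$. Divide by the number of blocks and let $\ell\to\infty$.
\end{proof}

\begin{lemma}\label{two}
For large $z$, the translation invariant Gibbs states with activities $(z,z)$ are the convex combinations of two ergodic states $\sigma^0_z$ and $\sigma^1_z$. Their densities are $(\rho^+,\rho^-)$ and $(\rho^-,\rho^+)$, with $\rho^-\le e^{-cz}$ and $z/2\le\rho^+\le z$.
\end{lemma}
\begin{proof}
Let $O_i$ be the set of blocks that contain a particle of type $i$. Let $\Omega_i$ be the tail event that $O_{1-i}$ has no infinite $*$-connected component.

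\emph{Step 1: $\sigma(\Omega_0\cup\Omega_1)=1$ for each translation invariant Gibbs state $\sigma$.} By Lemma \ref{pei}, all contours are almost surely finite. For a contour $\mathcal C$, let $\overline{\mathcal C}$ be the complement of the infinite nearest-neighbor component of $\mathbb Z^d\setminus\mathcal C$. Let $\partial\mathcal C$ consist of the blocks outside $\overline{\mathcal C}$ that are $*$-adjacent to $\mathcal C$. These blocks are good, and each $*$-path leaving $\overline{\mathcal C}$ meets $\partial\mathcal C$. By Kesten's theorem, see \cite{T}, $\partial\mathcal C$ is connected. For a given block $q$, the mean number of contours with $q\in\overline{\mathcal C}$ is at most
\begin{equation}\label{cover}
\sum_{k\geq1}(2k+1)^de^{-czk}\le Ce^{-cz}.
\end{equation}

Call a block \emph{exterior} if it lies in no $\overline{\mathcal C}$. Any two exterior blocks are joined by a path of good blocks. Indeed, take a nearest-neighbor path between them. For each contour $\mathcal C$ that it meets, replace the part from the first to the last visit by a path in $\partial\mathcal C$. So all exterior blocks are good of one type, say $\iota$.

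By (\ref{cover}), a nonexterior block lies in some $\overline{\mathcal C}$ that is maximal under inclusion. Then all blocks of $\partial\mathcal C$ are exterior. To see this, note that $\mathcal C$ and its $*$-neighbors form a connected set disjoint from any other contour $\mathcal C'$. If this set met $\overline{\mathcal C'}$, we would have $\overline{\mathcal C}\subsetneq\overline{\mathcal C'}$. Since $O_{1-\iota}$ contains no exterior block, its components are finite. That is, $\Omega_\iota$ occurs.

\emph{Step 2: at most one Gibbs state is carried by $\Omega_0$.} In a Gibbs state, $\gamma_0$ given $\gamma_1$ is Poisson with intensity $ze^{-E_0}$, by (\ref{gnz}) and Mecke's characterization. Averaging (\ref{gnz}) over $\gamma_0$ shows that $\gamma_1$ is a Gibbs process with conditional intensity
\[
z\exp\Big(-z\int\big(1-e^{-\phi(x-y)}\big)e^{-E_0(y,\gamma)}dy\Big).
\]
This function increases with $\gamma_1$ and has range $2r_\phi$. Let $\mathsf P_S$ be the law of this process in a bounded set $S$ with empty boundary condition. Let $G$ be a bounded increasing local function of $\gamma_1$. By the comparison theorem, $\mathsf P_S(G)\le\sigma'(G)$ for each Gibbs state $\sigma'$, provided $S$ contains the window on which $G$ depends.

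Let $\sigma$ be Gibbs with $\sigma(\Omega_0)=1$, and let $\Lambda$ be a large cube of blocks. Remove from $\Lambda$ the components of $O_1$ that meet $\Lambda^c$, together with their $*$-neighbors. Call the remainder $S$. The event $\{S=S_0\}$ is determined by $\gamma_1\setminus S_0$. On this event, $\gamma_1\setminus S_0$ has no point within distance $2r_\phi$ of $S_0$. So the conditional law in $S_0$ is $\mathsf P_{S_0}$. As $\Lambda\uparrow\R^d$, the set $S$ contains the window of $G$ with probability tending to one. Hence $\sigma(G)\le\sigma'(G)$. If also $\sigma'(\Omega_0)=1$, the laws of $\gamma_1$ agree, and so $\sigma=\sigma'$.

\emph{Step 3: the two phases.} There is a translation invariant Gibbs state that is symmetric in the types. By Step 1, it gives $\Omega_0$ positive probability. Conditioning on a tail event preserves the Gibbs property, so there is a Gibbs state $\sigma_z^0$ carried by $\Omega_0$. By Step 2 it is tail trivial. It is the only Gibbs state with the stochastically smallest $\gamma_1$, and so it is translation invariant. Define $\sigma_z^1$ by exchanging the types. Conditioning on $\Omega_0$ and on its complement shows that each translation invariant Gibbs state is a combination of these two.

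Denote the densities of $\sigma_z^0$ by $(\rho^+,\rho^-)$. By minimality, $\rho^-\le\rho^+$. The state $\sigma_z^0$ is mixing, so $\iota$ is almost surely constant. Particles of type $1-\iota$ lie in nonexterior blocks, and $\sigma_z^0(N(q)^2)\le Cz^2$. By (\ref{cover}) and the Cauchy-Schwarz inequality, their density is at most $e^{-cz}$, with a smaller $c$. Thus $\rho^-\le e^{-cz}$. Finally, (\ref{gnz}) gives $ze^{-\rho^-\langle\phi\rangle}\le\rho^+\le z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T4}]
By Lemma \ref{two}, all translation invariant Gibbs states with activities $(z,z)$ have the same total density $m(z)=\rho^++\rho^-\in[z/2,2z]$. The function $m$ is continuous. Indeed, let $z^{(j)}\to z$. By Lemma \ref{comp}, every subsequence of $\sigma^0_{z^{(j)}}$ has a further subsequence that converges on tame functions. The limit satisfies (\ref{gnz}) with activities $(z,z)$, and so has total density $m(z)$.

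Hence, if $\rho_*$ is large and $\rho_0+\rho_1>\rho_*$, there is $z\geq(\rho_0+\rho_1)/2$ with $m(z)=\rho_0+\rho_1$. Take $c_*=c/4$, with $c$ from Lemma \ref{two}. For $\rho\in\mathcal S$ we get
\[
\rho^-\le e^{-2c_*(\rho_0+\rho_1)}<\min\{\rho_0,\rho_1\}.
\]
So exactly one convex combination of $\sigma_z^0$ and $\sigma_z^1$ has densities $\rho$, namely the one in (\ref{lever}). By Lemma \ref{conv}, $z(\rho)=(z,z)$, and this combination is the only element of $\cG_\rho$. Theorems \ref{T1} and \ref{T2} now give (\ref{lever}).

We have also shown that no ergodic Gibbs state has its densities in $\mathcal S$. The ergodic components of a translation invariant Gibbs state are Gibbs. By Theorem \ref{T1}(a), every limit point is therefore a mixture of ergodic states with densities outside $\mathcal S$. The ergodic theorem gives the last assertion.
\end{proof}

\end{document}
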